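\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf Extremes and Multiplicative Chaos of Nodal Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
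\maketitle

\begin{abstract}
We study the number of zeros of a random spherical harmonic of degree $n$ on a
great circle, as a random function of the circle. Once standardized, these
numbers become independent, and tightness fails. We prove that at the scale
$\sqrt n$ they converge to a \emph{log-correlated} Gaussian field, and that
their exponential converges to \emph{Gaussian multiplicative chaos}. Our main
theorem places their maximum and minimum at distances of order $\sqrt n\log n$
from the mean, with explicit and different constants. The minimum is the one
suggested by the Gaussian limit. The maximum is strictly larger, and is
attained on a \emph{scar}: a geodesic carrying a Gaussian beam of energy
$(1-\frac1{4\pi})\log n$.

\medskip\noindent{\bf AMS 2020:} 60G60, 60G70, 60G57, 58J50.
\end{abstract}

\section{Introduction}
\subsection{Overview and motivation}

This paper describes how the nodal set of a random spherical harmonic meets
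all the geodesics of the sphere at once. We prove functional limit theorems
for the field of intersection numbers (Theorem~\ref{thm1}), and we find the
leading order of its extremes and its multifractal spectrum
(Theorem~\ref{thm2}). The main tool is a reduction to the second Wiener chaos
that holds simultaneously on every geodesic (Theorem~\ref{thm3}).

Our starting point is the theorem of Gass and Peccati \cite{GP}. For stationary
fields with square-integrable covariance, they show that the nodal measure
converges to a Brownian sheet, and they deduce limit laws for its suprema. They
single out two situations beyond the reach of this approach: random waves,
whose covariance decays too slowly, and models whose limit is non-separable, as
in \cite{BS,NPV}. Intersections of a random wave with geodesics belong to both.
Their finite-dimensional limit is a \emph{total disorder} process, like the one
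found in \cite{NPV} for the second chaos of the nodal length, and it says
nothing about suprema.

We show that this total disorder hides a log-correlated field. The same
happens for eigenvalue counts and characteristic polynomials of random
matrices, where the Gaussian limit predicts the extremes correctly
\cite{FHK,ABB,CFLW}. Here the prediction is right for the minimum and wrong for
the maximum. The cause is the filaments, or scars, first observed in
simulations by O'Connor, Gehlen and Heller \cite{OGH}. Gass, Peccati and
Stecconi \cite{GPS} relate scars to a white noise on the space of lines, and
note that they are essentially invisible in nodal pictures.
Theorem~\ref{thm2} shows that the extreme intersection numbers do detect them.

For nodal intersections with one fixed curve, see for instance \cite{TZ,RW}.
The order of the variance on one line of Berry's model follows from
\cite{ABF}, and Theorem~\ref{thm1}(b) is a spherical relative of the limit
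theorems of \cite{GPS}. The closest uniform result known to us is due to Tacy
\cite{Tac}, who proves that the $L^2$ mass of a random wave equidistributes on
all line segments.

\subsection{Notation}

We write $\G=S^2/\{\pm1\}$, and identify $\om\in\G$ with the great circle
$\om^\perp$. Functions on $\G$ are even functions on $S^2$, the uniform
probability measure is $\sigma$, and $H^{-s}(\G)$ is the usual Sobolev space.
The quantity $\theta=\theta(\om,\om')=|\om\times\om'|$ is comparable to the
distance on $\G$, and $B(\om,\rho)=\{\om':\theta<\rho\}$. The Legendre
polynomials satisfy (see \cite[Thm.~7.3.3]{Sze} for the first bound)
\begin{equation}\label{e:leg}
|P_l(\om\cdot\om')|\le\min\big(1,(l\theta)^{-1/2}\big),\qquad
1-P_l(\om\cdot\om')\le Cl^2\theta^2\quad(l\text{ even}).
\end{equation}
The degree $n$ is always large. The constants $c,C>0$ may depend on fixed
parameters, but not on $n$. \emph{With high probability} means with probability
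tending to $1$, and $o_\PP(1)$ is a term that tends to $0$ in probability. We
write $\|M\|_3=(\tr|M|^3)^{1/3}$.

\subsection{Setting}

Let $f_n$ be the centered Gaussian field on $S^2$ with covariance
$P_n(x\cdot y)$. It is the random spherical harmonic of degree $n$, and its
local scaling limit is Berry's random wave. We set
\[
Z_n(\om)=\#\{x\in\om^\perp: f_n(x)=0\},\qquad
X_n(\om)=\sqrt{\frac{\pi}{2n}}\,\big(Z_n(\om)-\E Z_n(\om)\big).
\]
Almost surely $Z_n\le2n$ everywhere, and $\E Z_n(\om)=\sqrt{2n(n+1)}$.

The \emph{Gaussian beam} along $\om^\perp$ is the harmonic $(x_1+ix_2)^n$,
written in coordinates with pole $\om$ and normalized in $L^2(\sigma)$. Its
\emph{energy} $\EE_n(\om)$ is the squared modulus of its scalar product with
$\sqrt{2n+1}\,f_n$. For fixed $\om$, this is a standard exponential variable.

Let $W$ be a white noise on $(S^2,\sigma)$, and define the random distribution
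\[
X(\om)=\frac1{\sqrt\pi}\int_{S^2}h(\om\cdot x)\,W(\mathrm dx),\qquad
h(\xi)=\frac{2\xi^2-1}{\sqrt{1-\xi^2}}.
\]
Its covariance kernel is $\CC(\om,\om')=\frac1\pi\log\frac1\theta+O(1)$. Let
$X_{\le L}$ be its projection on the harmonics of degree at most $L$. The
\emph{Gaussian multiplicative chaos} $\MM_\beta$ \cite{Kah} is the almost sure
weak limit of the martingale
\[
\MM^L_\beta=\exp\Big(\beta X_{\le L}-\frac{\beta^2}2\Var X_{\le L}\Big)\sigma .
\]
With this normalization, the subcritical phase is $|\beta|<2\sqrt\pi$.

\subsection{Main results}

Part (a) of our first theorem rules out a functional limit theorem of the kind
proved in \cite{GP}. Parts (b) and (c) provide the replacement.

\begin{theorem}\label{thm1}
As $n\to\infty$, the following statements hold.
\begin{itemize}
\item[\rm(a)] One has $\Var X_n(\om)=\frac1\pi\log n+O(1)$. The standardized
values of $X_n$ at distinct points of $\G$ converge in law to independent
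standard Gaussian variables.
\item[\rm(b)] The field $X_n$ converges in law to $X$ in $H^{-s}(\G)$, for
every $s>0$.
\item[\rm(c)] If $-2\sqrt\pi<\beta<1$, there are constants
$z_n\asymp n^{\beta^2/2\pi}$ such that $z_n^{-1}e^{\beta X_n}\sigma$ converges
in law to $\MM_\beta$ for the weak topology, jointly with {\rm(b)}.
\end{itemize}
\end{theorem}

By Crofton's formula, the nodal length equals $\pi\int Z_n\dd\sigma$. The
identity $\int_{-1}^1h=0$ thus expresses Berry's cancellation \cite{Wig}, which
takes place only after averaging over the circles.

The range of $\beta$ in (c) is not symmetric. Our main theorem explains why. Set
\[
x_-=-\frac2{\sqrt\pi}\approx-1.128,\qquad
x_+=1+\frac1{4\pi}+\frac1{\sqrt\pi}\approx1.644,
\]
and
\[
I(x)=\begin{cases}
\pi x^2/2&\text{if }x\le\frac1\pi,\\[2pt]
x-\frac1{2\pi}&\text{if }\frac1\pi\le x\le1+\frac3{4\pi},\\[2pt]
1+\pi\big(x-1-\frac1{4\pi}\big)^2&\text{if }x\ge1+\frac3{4\pi}.
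\end{cases}
\]
Note that $I(x_\pm)=2$.

\begin{theorem}\label{thm2}
As $n\to\infty$,
\begin{align*}
\max_\G Z_n&=\sqrt2\,n+\big(x_++o_\PP(1)\big)\sqrt{2n/\pi}\,\log n,\\
\min_\G Z_n&=\sqrt2\,n+\big(x_-+o_\PP(1)\big)\sqrt{2n/\pi}\,\log n.
\end{align*}
Uniformly over the maximizers $\om^*$ of $Z_n$,
\[
\EE_n(\om^*)=\Big(1-\frac1{4\pi}+o_\PP(1)\Big)\log n .
\]
Moreover, $\sigma\{X_n\ge x\log n\}=n^{-I(x)+o_\PP(1)}$ for $0\le x<x_+$, and
$\sigma\{X_n\le x\log n\}=n^{-I(x)+o_\PP(1)}$ for $x_-<x\le0$.
\end{theorem}

The function $I$ is the Legendre transform of
\[
\Lambda(\beta)=\frac{\beta^2}{2\pi}\quad(\beta\le1),\qquad
\Lambda(\beta)=\frac{\beta^2}{4\pi}+\Big(1+\frac1{4\pi}\Big)\beta-1\quad(\beta\ge1).
\]
The free energy therefore has a first-order transition inside the Gaussian
subcritical phase.

\begin{corollary}\label{cor}
For $|\beta|\le2\sqrt\pi$, one has
$\int e^{\beta X_n}\dd\sigma=n^{\Lambda(\beta)+o_\PP(1)}$. Since
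$\Lambda(\beta)>\beta^2/2\pi$ for $1<\beta\le2\sqrt\pi$, the threshold $1$ in
Theorem~\ref{thm1}{\rm(c)} cannot be raised.
\end{corollary}

Here is the reason for the value of $x_+$. The space $\G$ contains about $n$
cells of size $n^{-1/2}$, which is the width of a beam, and each of them
contains about $n$ cells of size $n^{-1}$. The field $X_n$ is roughly the sum
of three terms: a Gaussian field that is constant on the large cells, the beam
energy, and a Gaussian field that varies inside the large cells. Giving them
the values $a\log n$, $y\log n$ and $b\log n$ has probability about
$n^{-\pi a^2-y-\pi b^2}$. As in Derrida's two-level model \cite{Der}, one must
maximize $a+y+b$ under the constraints $\pi a^2+y\le1$ and
$\pi a^2+y+\pi b^2\le2$.

Let $Q_n$ be the projection of $X_n$ on the second Wiener chaos, and let
$R_n=X_n-Q_n$. The extremes are transferred from $Q_n$ to $X_n$ by the next
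statement.

\begin{theorem}\label{thm3}
There is a constant $C$ such that
$\PP\big(\sup_\G|R_n|>C(\log n)^{2/3}\big)\le Cn^{-2}$.
\end{theorem}

\begin{remark}
We obtain the leading order of the extremes only, not their lower-order
corrections or limit laws. Several general methods are borrowed: the multiscale
second moment method of Kistler \cite{Kis}, rooted measures as in
\cite{Ber,Sha}, decoupling inequalities going back to \cite{KLS}, and the count
of unstable intervals as in \cite{NZ}. The ingredients specific to this paper
are Propositions~\ref{p:cov} and~\ref{p:tail}.
\end{remark}

\section{Proof}
\subsection{Second chaos and quadratic forms}

The function $g=\sqrt{2n+1}\,f_n$ is a standard Gaussian vector in the space of
real harmonics of degree $n$, with the norm of $L^2(\sigma)$. We have
$\|f_n\|_\infty\le|g|\le2\sqrt n$ outside an event of probability $e^{-cn}$.

For $\om\in S^2$, let $J_\om$ be the self-adjoint generator of the rotations
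around $\om$, acting on the complexified space. It is linear in $\om$ and has
the simple eigenvalues $m=-n,\dots,n$. Let $a_m$ be the coordinates of $g$ in an
orthonormal eigenbasis, chosen so that $a_{-m}=\overline{a_m}$. Then
$\EE_n(\om)=|a_n|^2$.

Let $T(t)$ be the restriction of $f_n$ to $\om^\perp$, where $t$ is $n$ times
the arclength and is taken modulo $2\pi n$. By the Fourier expansion of
$P_n(\cos\cdot)$, and with a suitable choice of phases,
\begin{equation}\label{e:T}
T(t)=\sum_{j=0}^n\sqrt{p_j}\,a_{n-2j}\,e^{i\xi_jt},\qquad
\xi_j=1-\frac{2j}n,\quad p_j=u_ju_{n-j},\quad u_j=4^{-j}\binom{2j}j.
\end{equation}
We have $\Var T=1$ and $\Var T'=\lambda^2:=\frac{n+1}{2n}$. The second chaos of
the number of zeros is (see \cite{KL})
\begin{equation}\label{e:Z2}
Z_n[2]=\int_0^{2\pi n}q(T,T')\dd t,\qquad
q(y,y')=\frac\lambda{2\pi}\Big(\frac{y'^2}{\lambda^2}-y^2\Big).
\end{equation}

For a real symmetric operator $M$, put $Q_M=\frac12(\langle g,Mg\rangle-\tr M)$.
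Then $\Cov(Q_M,Q_{M'})=\frac12\tr MM'$. If the eigenvalues of $M$ are smaller
than $1$, then
\begin{equation}\label{e:Gamma}
\Gamma(M):=\log\E e^{Q_M}-\tfrac12\Var Q_M=\tfrac12\tr\Phi(M),\qquad
\Phi(x)=-\log(1-x)-x-\tfrac{x^2}2 .
\end{equation}
A \emph{weight} is a real even function $v$ on $\{-n,\dots,n\}$. We write
$v_k=v(n-k)$ for $0\le k\le n$, and $\|v\|^2=\sum_mv(m)^2$. We set
\[
Q[v](\om)=Q_{v(J_\om)}=\frac12\sum_mv(m)\big(|a_m|^2-1\big).
\]
We call $v$ \emph{tame} if $|v_k|\le C(k+1)^{-1/2}$. In that case
$\|v(J_\om)\|_3$ is bounded, and it tends to $0$ if $\|v\|_\infty\to0$.

By \eqref{e:T} and \eqref{e:Z2}, we have $Q_n=Q[w]$, where
\[
w_k=\big(1+(-1)^k\big)b_k,\qquad b_k=\tfrac12c_{\lfloor k/2\rfloor},\qquad
c_j=\sqrt{\pi(n+1)}\;p_j\Big(\frac{\xi_j^2}{\lambda^2}-1\Big).
\]
Stirling's formula gives $c_j=u_j(1+O(\frac{j+1}n))$ for $j\le n/2$. Since
$u_{j+1}/u_j=1-\frac1{2j+2}$, we also obtain
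\begin{equation}\label{e:b}
b_k^2=\frac1{2\pi(k+1)}+O\Big(\frac1{(k+1)^2}+\frac1n\Big),\qquad
|b_{k+1}-b_k|\le\frac C{(k+1)^{3/2}}.
\end{equation}
Thus $w$ is tame, $w_0=1+O(1/n)$, and $-o(1)\le w_k\le\frac12+o(1)$ for $k\ge1$.

\begin{lemma}\label{l:lap}
Let $M=v(J_\om)+v'(J_{\om'})+N$, where all the data may depend on $n$. Assume
that $v,v'$ are tame and at most $1-c$, with $0<c<1$, that $\|N\|_3\to0$, and
that either $v'=0$ or $n\theta^2\to\infty$. Then $M\le1-c+o(1)$, and
\[
\Gamma(M)=\Gamma(v(J_\om))+\Gamma(v'(J_{\om'}))+o(1)=O(1).
\]
\end{lemma}
\begin{proof}
We have $|\Phi'(x)|\le Cx^2$ for $x\le1-c/2$. By H\"older's inequality,
$\Gamma$ is bounded and Lipschitz for $\|\cdot\|_3$ on the convex set
$\{M\le1-c/2,\ \|M\|_3\le C\}$. Discarding $N$ and the indices $k>k_1$ changes
$M$ by $O(k_1^{-1/6})+o(1)$ in this norm. It therefore suffices to show that,
for fixed $k_1$, the remaining eigenvectors at $\om$ are asymptotically
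orthogonal to those at $\om'$ when $n\theta^2\to\infty$.

Let $J_\om e=me$ and $J_{\om'}e'=m'e'$, with unit vectors and
$|m|,|m'|\ge n-k_1$. Write $\om'=(\om\cdot\om')\om+\theta x$, with $x\perp\om$.
Then
\[
(m'-m\,\om\cdot\om')\langle e,e'\rangle=\theta\langle J_xe,e'\rangle .
\]
The first factor has modulus at least $n\theta^2/2-k_1$, and
$|J_xe|^2\le n(n+1)-m^2\le n(2k_1+1)$. Hence $\langle e,e'\rangle\to0$.
\end{proof}

\subsection{Covariance estimate}

Rotations act by conjugation on the operators of the space of harmonics. By the
Clebsch--Gordan rule, this action contains each irreducible representation of
degree $l=0,\dots,2n$ exactly once. In each of them, the operators commuting
with $J_\om$ form a line, spanned by some $t_l(J_\om)$ with $\|t_l\|=1$. The
map $\om\mapsto t_l(J_\om)$ is a spherical harmonic of degree $l$, and
$\tr t_l(J_\om)t_{l'}(J_{\om'})=\mathbf 1_{l=l'}P_l(\om\cdot\om')$. Since
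$J_\om^l$ is a polynomial of degree $l$ in $\om$, we may take for $t_l$ the
orthonormal polynomials of the counting measure on $\{-n,\dots,n\}$.

Write $\hat v_l=\langle v,t_l\rangle$, which vanishes for odd $l$. Let
$\Pi_{\le L}$ and $\Pi_{>L}$ be the projections on the corresponding degrees.
We obtain
\begin{equation}\label{e:spec}
\Cov\big(Q[v](\om),Q[v'](\om')\big)=\frac12\sum_l\hat v_l\hat v'_l\,P_l(\om\cdot\om').
\end{equation}
The Casimir operator acts by $l(l+1)$ in degree $l$. Its quadratic form at
$v(J_\om)$ is $\|[J_+,v(J_\om)]\|_{HS}^2$, where the raising operator $J_+$ has
entries $\sqrt{(n-m)(n+m+1)}$. Therefore
\begin{equation}\label{e:dir}
\DD(v):=\sum_ll(l+1)\hat v_l^2=2\sum_{k=0}^{n-1}(k+1)(2n-k)(v_{k+1}-v_k)^2 .
\end{equation}

The same index $k$ contributes to two different scales. The smooth part $b_k$
of $w$ lives at degree $\sqrt{n/k}$, and the oscillating part $(-1)^kb_k$ lives
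at degree $\sqrt{nk}$. This suggests an explicit substitute for $\Pi_{\le L}w$.
Let $\chi(x)=\min(1,\max(0,x-1))$. For real $L\in[1,n]$, define
\[
w^L_k=\begin{cases}
\chi(k/k_0)\,b_k,&k_0=n/L^2,\quad\text{if }L\le\sqrt n,\\
w_k-(-1)^k\chi(k/k_0)\,b_k,&k_0=L^2/n,\quad\text{if }L>\sqrt n,
\end{cases}
\qquad Q^L=Q[w^L].
\]
These weights are tame, and $w^1=0$, $w^n=w$. For fixed $\eta>0$,
\begin{equation}\label{e:small}
\|w^L\|_\infty\to0\ \text{ if }L\le n^{1/2-\eta},\qquad
\|w-w^L\|_\infty\to0\ \text{ if }L\ge n^{1/2+\eta}.
\end{equation}

\begin{proposition}\label{p:cov}
Uniformly in $L,L'\in[1,n]$, one has $\DD(w^L)\le CL^2$,
$\Var Q^L=\frac1\pi\log L+O(1)$, and
\begin{equation}\label{e:cov}
\Cov\big(Q^L(\om),Q^{L'}(\om')\big)=\frac1\pi\log\ell+O\big(\sqrt{\log2\ell}\,\big),
\qquad\ell=\min(L,L',1/\theta).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{e:b}, the variance equals $\frac1{2\pi}\log\frac n{k_0}+O(1)$ if
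$L\le\sqrt n$, and $\frac1\pi\log k_0+\frac1{2\pi}\log\frac n{k_0}+O(1)$
otherwise. By \eqref{e:dir}, $\DD(w^L)$ is at most $Cn/k_0$ in the first case
and $Cnk_0$ in the second. This proves the first two claims, and gives
$\|\Pi_{>L}w^L\|\le C$.

We next show that $\|\Pi_{\le L}(w-w^L)\|\le C$. Let $v$ be a weight of degree
at most $L$ with $\|v\|=1$, so that $\DD(v)\le2L^2$. If $L>\sqrt n$, put
$d_k=\chi(k/k_0)b_k$. Its increments are $O((k+1)^{-3/2})$. Pairing consecutive
terms and using \eqref{e:dir}, we get
\[
\Big|\sum_k(-1)^kd_kv_k\Big|\le C+\sum_k|d_k||v_{k+1}-v_k|
\le C+CL\Big(\sum_k\frac{d_k^2}{n(k+1)}\Big)^{1/2}\le C .
\]
If $L\le\sqrt n$, then $w_k-w^L_k=(-1)^kb_k+(1-\chi(k/k_0))b_k$. The same
computation, with $d=b$, handles the first term. For the second one, choose
$k'\in[k_0/2,k_0]$ with $|v_{k'}|\le Ck_0^{-1/2}$. Comparing $v_k$ with
$v_{k'}$ by means of \eqref{e:dir} gives
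\[
|v_k|\le Ck_0^{-1/2}\Big(\log\frac{8k_0}{k+1}\Big)^{1/2}\quad\text{for }k\le2k_0.
\]
Hence $\sum_{k\le2k_0}|b_kv_k|\le C$. We have proved that
\begin{equation}\label{e:LP}
\|w^L-\Pi_{\le L}w\|\le C .
\end{equation}
The definition shows that $\|w^{2H}-w^H\|\le C$ for $1\le H\le n/2$. Together
with \eqref{e:LP} and the bound on $\DD(w^L)$, this gives
\begin{equation}\label{e:dyad}
\sum_{H<l\le2H}(\hat w^L_l)^2\le C\min(1,L/H)^2,\qquad H\ge1 .
\end{equation}
Now use \eqref{e:spec}. By \eqref{e:leg} and \eqref{e:dyad}, a dyadic block with
$H\ge\ell$ contributes $O((\ell/H)^{1/2})$, and replacing $P_l$ by $1$ for
$l\le\ell$ costs $O(1)$. The covariance is thus
$\frac12\langle\Pi_{\le\ell}w^L,\Pi_{\le\ell}w^{L'}\rangle+O(1)$. By
\eqref{e:LP}, both vectors are at bounded distance from $w^\ell$, and
\eqref{e:cov} follows.
\end{proof}

We also need the limits at fixed degree. The measure $\sum_jp_j\delta_{\xi_j}$
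converges to the arcsine law. By the Gram--Schmidt construction,
$\sqrt{2n}\,t_l(n\xi)\to\sqrt{2l+1}\,P_l(\xi)$ uniformly on $[-1,1]$. Hence
\begin{equation}\label{e:coef}
\tfrac12\hat w_l^2\longrightarrow\frac{2l+1}{4\pi}\Big(\int_{-1}^1hP_l\Big)^2,
\end{equation}
which is the coefficient of $P_l$ in $\CC$ by the Funk--Hecke formula. By
\eqref{e:leg} and \eqref{e:dyad}, the Legendre series of $\CC$ converges locally
uniformly off the diagonal, and
\begin{equation}\label{e:covlim}
\Cov(Q_n(\om),Q_n(\om'))\to\CC(\om,\om')\qquad(\om\ne\om').
\end{equation}
Finally, let $\varphi$ be a fixed polynomial of degree $L$. Then
\begin{equation}\label{e:Nphi}
\langle Q_n,\varphi\rangle=Q_{N_\varphi},\qquad
N_\varphi=\int\varphi(\om)\,(\Pi_{\le L}w)(J_\om)\dd\sigma(\om),\qquad
\|N_\varphi\|_{op}\le Cn^{-1/2}.
\end{equation}
In particular, $\|N_\varphi\|_3\to0$.

\begin{lemma}\label{l:max}
Let $v$ be tame, with $v\le1-c$ and $\DD(v)\le CL^2$ for some $L\in[1,n]$. For
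fixed $x>0$,
\[
\PP\Big(\max_\G Q[v]\ge\tfrac12\Var Q[v]+2\log L+x\log n\Big)\le n^{-x+o(1)}.
\]
\end{lemma}
\begin{proof}
Fix a small $\eta>0$. Take a coarse net of mesh $n^{-\eta}/L$ and a fine net of
mesh $n^{-3}$. When $|g|\le2\sqrt n$, the polynomial $Q[v]$ is $Cn^2$-Lipschitz
by Bernstein's inequality, so only the fine net matters. By \eqref{e:leg} and
\eqref{e:spec}, the increment between a fine point and the nearest coarse point
has variance at most $Cn^{-2\eta}$. By \eqref{e:Gamma}, it exceeds $1$ with
probability at most $Ce^{-cn^\eta}$. It remains to apply Markov's inequality
and Lemma~\ref{l:lap} to $e^{Q[v]}$ at the $O(n^{2\eta}L^2)$ coarse points.
\end{proof}

\subsection{Tail estimate and proof of Theorem \ref{thm3}}

We use the following Gaussian H\"older inequality \cite[Thm.~1]{CDP}. Let
$\zeta$ be a standard Gaussian vector, and let $\mathsf P_i$ be finitely many
orthogonal projections with $\sum_i\mathsf P_i\le\kappa$. Then, for nonnegative
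measurable functions $F_i$,
\[
\E\prod_iF_i(\mathsf P_i\zeta)\le\prod_i\big(\E F_i(\mathsf P_i\zeta)^\kappa\big)^{1/\kappa}.
\]
Suppose that $D_i\in[0,2]$ is a function of $\mathsf P_i\zeta$, and put
$\mu=\sum\E D_i$. The inequality gives
$\log\E e^{\tau(\sum D_i-\mu)}\le C\kappa\mu\tau^2$ for $|\tau|\le1/\kappa$.
Consequently,
\begin{equation}\label{e:bern}
\PP\Big(\Big|\sum_iD_i-\mu\Big|>C\big(\sqrt{\kappa\mu x}+\kappa x\big)\Big)\le2e^{-x}.
\end{equation}

For $\beta<1$, let $\PP^\beta_\om$ be the probability measure with density
proportional to $e^{\beta Q_n(\om)}$.

\begin{proposition}\label{p:tail}
Fix $\beta<1$. For every $r\ge0$,
\[
\PP^\beta_\om\big(|R_n(\om)|>r\big)\le C\big(e^{-cr^{3/2}}+n^{-28}\big).
\]
Moreover, outside an event of $\PP^\beta_\om$-probability $Cn^{-29}$, every
real trigonometric polynomial $\tilde T$ of degree at most $n$ in $t/n$ with
$\|\tilde T-T\|_\infty\le n^{-10}$ has $Z_n(\om)+O(n^{2/5})$ zeros.
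\end{proposition}
\begin{proof}
In this proof, all probabilities and moments refer to $\PP^\beta_\om$. Under
this measure, $T$ has the law \eqref{e:T} with $p_j$ replaced by
$\tilde p_j=p_j/(1-\beta c_j)\asymp p_j$. For $i\ge0$, let $V_i$ be the sum of
the terms with $\min(j,n-j)+1\le2^{-i}n/4$. These are the frequencies near the
singular edges $\pm1$ of the spectrum. Let $U=T-V_0$.

\medskip\noindent\emph{Step 1: the edges of the spectrum.}
Let $\eps_i=2^{-i/2}$, and consider an index $i$ with $V_i\ne0$, so that
$\eps_i\ge n^{-1/2}$. The variances of $V_i$ and $V_i'$ are at most $C\eps_i$.
The variances $s_0^2,s_1^2$ of $T-V_i$ and of its derivative are bounded below,
and they differ from $1$ and $\lambda^2$ by $O((i+1)\eps_i)$. By the Kac--Rice
formula \cite[Thm.~3.2]{AW},
\[
G_i:=\E\big[Z_n-Z_n[2]\mid V_i\big]=\int_0^{2\pi n}(\psi_i-q)(V_i,V_i')\dd t+\text{const},
\]
where, with $\mathcal N$ a standard Gaussian variable,
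\[
\psi_i(y,y')=\frac{e^{-y^2/2s_0^2}}{\sqrt{2\pi}\,s_0}\,\E|y'+s_1\mathcal N|.
\]
This function is smooth and even. Its Taylor polynomial of order two is
$\frac{s_1}{\pi s_0}\big(1-\frac{y^2}{2s_0^2}+\frac{y'^2}{2s_1^2}\big)$. Writing
$\mathbf y=(y,y')$, we deduce that
\begin{equation}\label{e:psi}
|\nabla(\psi_i-q)(\mathbf y)|\le C|\mathbf y|\min\big(1,|\mathbf y|^2+(i+1)\eps_i\big).
\end{equation}
The terms of $V_i-V_{i+1}$ have $\tilde p_j\le C/(n\eps_i)$. By Parseval's
identity, the gradient of $G_i$ in their standard Gaussian coordinates satisfies
\[
|\nabla G_i|^2\le C\eps_i^{-1}A_i,\qquad
A_i=\int_0^{2\pi n}|\nabla(\psi_i-q)(V_i,V_i')|^2\dd t .
\]
Let $2\le p\le28\log n$. The first bound in \eqref{e:psi} dominates $A_i$ by a
positive quadratic form with trace $O(n\eps_i)$ and norm $O(\sqrt n)$. Hence
$\|A_i\|_{L^{p/2}}\le C(n\eps_i+p\sqrt n)$, which is $O(n\eps_i)$ when
$\eps_i\ge n^{-1/4}$. The second bound and Minkowski's inequality give
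$\|A_i\|_{L^{p/2}}\le Cn(i+1)^2(p\eps_i)^3$ for all $i$.

Apply the Gaussian inequality
$\|F-\E F\|_{L^p}\le C\sqrt p\,\|\nabla F\|_{L^p}$ \cite{Pis} conditionally on
$V_{i+1}$, and sum over $i$. We get
\begin{equation}\label{e:edge}
\|G_0-\E G_0\|_{L^p}\le C\sqrt{np}\sum_i\min\big(1,(i+1)p^{3/2}\eps_i\big)\le C\sqrt n\,p^{2/3}.
\end{equation}
The variances $s_0^2,s_1^2$ of $T$ and $T'$ themselves are within
$O(n^{-1/2}\log n)$ of $1$ and $\lambda^2$. The first-order terms cancel in
\begin{equation}\label{e:mean}
\E G_0=2n\frac{s_1}{s_0}-n\lambda\Big(\frac{s_1^2}{\lambda^2}-s_0^2\Big)=2n\lambda+O(\log^2n).
\end{equation}

\medskip\noindent\emph{Step 2: sign changes.}
For $0<\delta\le1$, let $\partial_\delta T=(T(\cdot+\delta)-T)/\delta$. We call
$(T,\partial_\delta T,\partial_\delta^2T)(t)$ the \emph{jet} of $T$ at $t$. A
linear combination of the entries of the jet of $U$ has variance
\[
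\sum_j\tilde p_j|\alpha_0+\alpha_1\tau_j+\alpha_2\tau_j^2|^2,\qquad
\tau_j=(e^{i\delta\xi_j}-1)/\delta,
\]
where the sum runs over the terms of $U$, for which $\tilde p_j\asymp1/n$. One
can form $cn$ disjoint triples of indices whose values $\tau_j$ are
$c$-separated. By Lagrange interpolation, the covariance matrix of this jet
has its eigenvalues in $[c,C]$, uniformly in $\delta$. The same is then true of
the jet of $T$.

Now take $\delta\in\{\pi/4,\pi/8,\dots\}$. Let $\zeta$ be the vector of standard
Gaussian coordinates of $U$, and let $\mathsf P_t$ be the projection on the span
of the three linear forms that give its jet at $t$. The discrete Parseval
identity yields
\[
\sum_{t\in\delta\Z}|\mathsf P_t\zeta|^2\le C\sum_{t\in\delta\Z}\sum_{a=0}^2|\partial^a_\delta U(t)|^2
\le\frac C\delta|\zeta|^2 ,
\]
where $t$ is taken modulo $2\pi n$. Thus \eqref{e:bern} applies to functions of
the jets of $T$, conditionally on $V_0$, with $\kappa=C/\delta$.

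Let $S_\delta$ be the number of sign changes of $T$ along the grid $\delta\Z$.
For $\delta<\pi/4$ and $t\in2\delta\Z$, let $D_{\delta,t}$ equal $2$ if the signs
of $T(t),T(t+\delta),T(t+2\delta)$ alternate, and $0$ otherwise. For
$\delta=\pi/4$, let it be the number of sign changes among these three values.
Then
\begin{equation}\label{e:tele}
S_{\delta_*}=\sum_{\delta\ge\delta_*}\sum_{t\in2\delta\Z}D_{\delta,t}\ \uparrow\ Z_n(\om)
\quad\text{almost surely as }\delta_*\to0 .
\end{equation}
Alternating signs force $|T|\le\delta^2|\partial_\delta^2T|$ and
$|\partial_\delta T|\le\delta|\partial_\delta^2T|$ at $t$. Since the jet of $U$
is nondegenerate,
\begin{equation}\label{e:D}
\PP(D_{\delta,t}\ne0\mid V_0)\le C\delta^3\big(1+|\partial_\delta^2V_0(t)|^2\big).
\end{equation}
The average of $V_0^2$ on the circle is at most $C$, outside an event of
probability $e^{-c\sqrt n}$. In that case the conditional mean of
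$\sum_tD_{\delta,t}$ is at most $Cn\delta^2$. Fix $\delta_*\asymp n^{-1/3}$, and
apply \eqref{e:bern} at each level $\delta\ge\delta_*$, with $p+\log(1/\delta)$
in place of $x$. Outside an event of probability $Ce^{-p}$, we obtain
\begin{equation}\label{e:bulk}
\big|S_{\delta_*}-\E[S_{\delta_*}\mid V_0]\big|\le C\sqrt{np}.
\end{equation}

\medskip\noindent\emph{Step 3: stability.}
Outside an event of probability $Cn^{-29}$, we have $\|T\|_\infty\le\log n$, and
$\max|T|\ge2n^{-10}$ on each interval $[i,i+1]$ with $0\le i\le2\pi n$. The
second property follows from the bounded density of the jet with $\delta=1/2$.
By Bernstein's inequality, all the derivatives of $\tilde T$ are then bounded by
$2\log n$. If $\tilde T$ has $m$ zeros in $[i,i+1]$, then
$n^{-10}\le2\log n/m!$. Hence $m\le C\log n$.

Call $t\in\delta_*\Z$ \emph{bad} if $|T(t)|\le1/n$, or if both
$|T(t)|\le3\delta_*^2\log n$ and $|\partial_{\delta_*}T(t)|\le3\delta_*\log n$.
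Given $V_0$, each point is bad with probability at most $Cn^{-1}\log^2n$. By
\eqref{e:bern}, there are at most $Cn^{1/3}\log^2n$ bad points, outside an event
of probability $2e^{-\log^2n}$.

If $\tilde T$ has two zeros in $[t,t+\delta_*]$, counted with multiplicity, then
$t$ is bad by Rolle's theorem. On a cell with no bad endpoint, $\tilde T$
therefore has one zero if $T$ changes sign between the endpoints, and none
otherwise. It follows that $\tilde T$ has $S_{\delta_*}+O(n^{2/5})$ zeros. This
applies to $T$ as well, which proves the second claim.

Since $0\le Z_n-S_{\delta_*}\le2n$, Markov's inequality now gives
$\E[Z_n-S_{\delta_*}\mid V_0]=O(n^{2/5})$ outside an event of probability
$Cn^{-28}$. Hence \eqref{e:bulk} also holds for $Z_n$. The quadratic form
$Z_n[2]-\E[Z_n[2]\mid V_0]$ has $O(n)$ bounded eigenvalues, so it obeys the same
bound. Together with \eqref{e:edge} and \eqref{e:mean}, this gives
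$|R_n(\om)|\le Cp^{2/3}$ outside an event of probability $Ce^{-p}$, for every
$2\le p\le28\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Proposition~\ref{p:tail}, with $\beta=0$ and $r=C(\log n)^{2/3}$, at the
$O(n^{24})$ points of a net of mesh $n^{-12}$. When $|g|\le2\sqrt n$, the
function $f_n$ is $2n^{3/2}$-Lipschitz. Its restriction to any great circle,
suitably parametrized, is then within $n^{-10}$ of its restriction to a circle
of the net. The two values of $X_n$ differ by $o(1)$ by the proposition, and so
do the two values of $Q_n$, by \eqref{e:Z2} and Bernstein's inequality.
\end{proof}

\subsection{Normal approximation of the remainder}

The remainder $R_n$ does not tend to zero pointwise. The next statement shows
that it affects the multiplicative chaos only through a constant factor.

\begin{proposition}\label{p:clt}
Fix $\om\ne\om'$ in $\G$. The variance $s_n^2=\Var R_n(\om)$ is bounded, and
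$\Cov(R_n(\om),R_n(\om'))\to0$. Fix also $\beta,\beta'<1$ and a polynomial
$\varphi$, and let $\tilde\PP$ have density proportional to
\[
\exp\big(\beta Q_n(\om)+\beta'Q_n(\om')+\langle Q_n,\varphi\rangle\big).
\]
Along any subsequence on which $s_n\to s$, the law of $(R_n(\om),R_n(\om'))$
under $\tilde\PP$ converges to that of two independent centered Gaussian
variables of variance $s^2$.
\end{proposition}
\begin{proof}
Under $\PP$, the covariance between two jet entries based at points $x,y$ of the
two circles, or of the same circle, is $O((1+n|x\times y|)^{-1/2})$. This
follows from \eqref{e:leg} and interior elliptic estimates at scale $1/n$,
because $P_n(x\cdot y)$ is an eigenfunction in each variable.

Under $\tilde\PP$, the vector $g$ is Gaussian with covariance
\[
(1-M)^{-1}=1+M+M(1-M)^{-1}M,\qquad M=\beta w(J_\om)+\beta'w(J_{\om'})+N_\varphi,
\]
and $M\le1-c$ by Lemma~\ref{l:lap}. Put $\eps=n^{-1/2}\log n$. If
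$\langle g,z\rangle$ is any jet entry, the bound $|c_j|\le C\sqrt n\,p_j$ gives
\[
\langle z,|w|(J_\om)z\rangle\le C\sqrt n\int_{\om^\perp}
\Cov\big(\langle g,z\rangle,f_n(y)\big)^2\dd y\le C\eps ,
\]
and likewise for $\om'$. By \eqref{e:Nphi} and the Cauchy--Schwarz inequality,
passing from $\PP$ to $\tilde\PP$ changes all covariances of jet entries by
$O(\eps)$. Under $\tilde\PP$, the jets are therefore uniformly nondegenerate,
and their correlations are at most $C\rho$, where
$\rho=(1+n|x\times y|)^{-2/5}$. As in \eqref{e:D}, we get
$\tilde\E D_{\delta,t}^2\le C\delta^3$.

Let $\tilde R_n$ be the projection of $X_n$ on the chaoses of order at least $4$
of $\tilde\PP$. Expand it by \eqref{e:tele}. The odd chaoses vanish, since each
$D_{\delta,t}$ is even. By Gebelein's inequality, the projections of
$D_{\delta,t}$ and $D_{\delta',t'}$ have covariance at most $C\rho^4$ times the
product of their $L^2$ norms. The levels $\delta,\delta'$ of $\tilde R_n$ thus
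have covariance bounded by
\[
C\sqrt{\delta\delta'}\;\frac1n\iint\rho^4\dd t\dd t'.
\]
The double integral is $O(n)$ on a single circle, and $O(n^{2/5})$ between two
distinct circles. The case $\tilde\PP=\PP$ gives the first two claims.

The same bound allows us to keep only finitely many levels. We may also keep
only finitely many chaoses, because for fixed $\delta$ the $D_{\delta,t}$,
viewed as functions of a standard Gaussian vector of $\mathbb R^3$, lie in a
compact subset of $L^2$. For a fixed level and a fixed order at least $4$, the
squared norms of the nontrivial contractions are at most
\[
\frac C{n^2}\sum_{t_1,\dots,t_4}\rho_{12}\,\rho_{24}^2\,\rho_{43}\,\rho_{31}^2
\le\frac C{n^2}\,\|(\rho_{tt'})\|_{HS}^2\,\|(\rho^2_{tt'})\|_{op}^2
\le Cn^{-2+6/5+2/5}\to0 .
\]
Multiple integrals whose contractions vanish and whose covariances converge are
jointly asymptotically Gaussian, by the theorems of Nualart--Peccati and
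Peccati--Tudor \cite[Thms.~5.2.7 and 6.2.3]{NP}. The limiting variance of
$\tilde R_n$ is $s^2$. Indeed, after the two truncations, the pairs with
$n|x\times y|>B$ contribute $O(B^{-3/5})$ to the variance. The terms coming from
the other pairs are uniformly continuous functions of the jet covariances, which
change by only $O(\eps)$.

It remains to compare $R_n$ with $\tilde R_n$. Let $D^\circ_{\delta,t}$ be the
projection of $D_{\delta,t}$ on the chaoses of order at least $4$ of $\PP$. Then
$R_n-\tilde R_n$ is $\sqrt{\pi/2n}$ times the sum of the projections of the
$D^\circ_{\delta,t}$ on the chaoses of order $0$ and $2$ of $\tilde\PP$. The
relative density of the two laws of a jet is $1+O(\eps)$ in $L^4$, and it equals
a quadratic polynomial up to $O(\eps^2)$ in $L^2$. The two projections therefore
have norms $O(\eps^2\delta^{3/2})$ and $O(\eps\delta^{3/2})$. Summing, and using
$\iint\rho^2\le Cn^{6/5}$ for the second one, we find
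\[
\|R_n-\tilde R_n\|_{L^2(\tilde\PP)}\le C\big(n^{1/2}\eps^2+n^{1/10}\eps\big)\to0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of {\rm(a)} and {\rm(b)}]
The variance is given by Propositions~\ref{p:cov} and~\ref{p:clt}. After
division by $\sqrt{\log n}$, the remainder is negligible, and any fixed linear
combination of values of $Q_n$ is a form $Q_M$ with $\|M\|_3\to0$. Part (a)
follows from \eqref{e:Gamma} and \eqref{e:cov}.

In the same way, \eqref{e:coef} and \eqref{e:Nphi} show that
$\langle Q_n,\varphi\rangle$ converges in law to $\langle X,\varphi\rangle$ for
every polynomial $\varphi$. By \eqref{e:dyad}, $\E\|Q_n\|_{H^{-s/2}}^2$ is
bounded, so $Q_n$ is tight in $H^{-s}$. By Proposition~\ref{p:clt},
$\E\|R_n\|_{L^2}^2$ is bounded and $\E\langle R_n,\varphi\rangle^2\to0$. Hence
$\E\|R_n\|_{H^{-s}}^2\to0$, which proves (b).
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
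Let $\nu_n=e^{\beta Q_n}\sigma/\E e^{\beta Q_n(\om)}$.

\medskip\noindent\emph{Step 1: small balls.}
We claim that
\begin{equation}\label{e:U}
\lim_{\rho\to0}\limsup_{n\to\infty}\E^\beta_\om\min\big(1,\nu_n(B(\om,\rho))\big)=0 .
\end{equation}
For integers $1\le r<\lfloor\log n\rfloor$, let
$A_r=\{\om':e^{-r-1}<\theta\le e^{-r}\}$. For $r=\lfloor\log n\rfloor$, let
$A_r=\{\om':\theta\le e^{-r}\}$. Fix a small $\eta>0$. Put $L=e^r$, unless this
number lies in $(n^{1/2-\eta},n^{1/2+\eta})$, in which case put
$L=n^{1/2+\eta}$. Thus $r\le\log L\le(1+5\eta)r$.

By \eqref{e:small}, Lemma~\ref{l:lap} applies to
$\beta(Q_n-Q^L)(\om)+\beta Q_n(\om')$ for $\om'\in A_r$. By \eqref{e:cov}, the
two terms have covariance $O(\sqrt r)$, and
$\Var(Q_n-Q^L)=\Var Q_n-\frac1\pi\log L+O(\sqrt r)$. Therefore
\[
\E^\beta_\om\big[e^{-\beta Q^L(\om)}\nu_n(A_r)\big]\le e^{-2r+C\sqrt r}L^{-\beta^2/2\pi}.
\]
For large $r$, the same two results give
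\[
\E^\beta_\om\exp\Big(r^{-1/2}\Big(\beta Q^L(\om)-\frac{\beta^2}\pi\log L\Big)\Big)\le C.
\]
By Markov's inequality, outside an event of $\PP^\beta_\om$-probability
$Ce^{-\eta\sqrt r}$,
\[
\nu_n(A_r)\le e^{-2r+2\eta r+C\sqrt r}L^{\beta^2/2\pi}\le Ce^{-\eta r}.
\]
The last inequality holds for small $\eta$ because $\beta^2<4\pi$. Summing over
$r$ proves \eqref{e:U}.

By Lemma~\ref{l:lap} and \eqref{e:cov}, we also have
$\E^\beta_\om\nu_n(\G\setminus B(\om,\rho))\le C_\rho$. Rotation invariance gives
$\E[\nu_n(\G);\nu_n(\G)>t]=\PP^\beta_\om(\nu_n(\G)>t)$, so the total masses are
uniformly integrable. Moreover, the expectation in \eqref{e:U} equals
$\E\int\min(1,\nu_n(B(\om,\rho)))\,\nu_n(\mathrm d\om)$. This integral is a lower
semicontinuous function of the measure, so no limit in law of $\nu_n$ has atoms.

\medskip\noindent\emph{Step 2: identification of the limit.}
Fix $A>0$, and let $R_n^A=\max(-A,\min(A,R_n))$. Define
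\[
\mu_n=m_n\sigma=e^{\beta R^A_n}\nu_n\big/\E e^{\beta R_n^A(\om)}.
\]
Let $(X,\mu)$ be a subsequential limit in law of $(Q_n,\mu_n)$. Since
$\mu_n\le C_A\nu_n$, both conclusions of Step 1 hold for $\mu_n$.

Write $\CC_\om=\CC(\om,\cdot)$. Let $F\ge0$ be a bounded continuous function of
finitely many harmonic coefficients. For $\om\ne\om'$, we have
\begin{align}
\E[F(Q_n)m_n(\om)]&\to\E F(X+\beta\CC_\om),\label{e:one}\\
\E[F(Q_n)m_n(\om)m_n(\om')]&\to e^{\beta^2\CC(\om,\om')}\,\E F(X+\beta\CC_\om+\beta\CC_{\om'}).\label{e:two}
\end{align}
To see this, it suffices to check the Laplace transforms, that is, the case
$F=e^{\langle\cdot,\varphi\rangle}$. The factors involving $R_n^A$ then cancel in
the limit by Proposition~\ref{p:clt}, and the terms $\Gamma$ cancel by
Lemma~\ref{l:lap}. The remaining covariances converge by \eqref{e:coef} and
\eqref{e:covlim}.

By \eqref{e:one} and uniform integrability,
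$\E[\mu\mid X_{\le L}]=\MM^L_\beta$. Hence $\E[\mu\mid X]=\MM_\beta$, and for all
measurable $H\ge0$,
\begin{equation}\label{e:root}
\E\int H(X,\om)\,\MM_\beta(\mathrm d\om)=\int\E H(X+\beta\CC_\om,\om)\dd\sigma(\om).
\end{equation}
The Legendre series of $\CC_\om$ converges locally uniformly away from $\om$.
Shifting $X$ by $\beta\CC_\om$ therefore multiplies $\MM_\beta$ by
$e^{\beta^2\CC_\om}$ there. Applying \eqref{e:root} twice, we see that the
right-hand side of \eqref{e:two} is the density of
$\E[F(X)\,\MM_\beta\otimes\MM_\beta]$ off the diagonal.

The left-hand side of \eqref{e:two} is bounded on compact sets that avoid the
diagonal. Fatou's lemma thus gives
$\E[\mu\otimes\mu\mid X]\le\MM_\beta\otimes\MM_\beta$ off the diagonal. Since
$\mu$ has no atoms, this holds everywhere. For continuous $\phi\ge0$, we obtain
\[
\E[\mu(\phi)^2\mid X]\le\MM_\beta(\phi)^2=\E[\mu(\phi)\mid X]^2 .
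\]
It follows that $\mu=\MM_\beta$.

\medskip\noindent\emph{Step 3: removal of the truncation.}
Let $\mathcal G$ be the event $\sup|R_n|\le C(\log n)^{2/3}$ of
Theorem~\ref{thm3}. Then
\[
\E\Big[\mathbf 1_{\mathcal G}\int\big|e^{\beta R_n}-e^{\beta R_n^A}\big|\dd\nu_n\Big]
\le\E^\beta_\om\big[e^{|\beta R_n(\om)|};\,A<|R_n(\om)|\le C(\log n)^{2/3}\big].
\]
By Proposition~\ref{p:tail}, this tends to $0$ when $n\to\infty$ and then
$A\to\infty$. In the same limit,
$\E e^{\beta R_n^A(\om)}/e^{\beta^2s_n^2/2}\to1$ by Proposition~\ref{p:clt}. This
proves (c), with
$z_n=e^{\beta^2s_n^2/2}\,\E e^{\beta Q_n(\om)}\asymp n^{\beta^2/2\pi}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}

\begin{proof}
By Theorem~\ref{thm3}, we may work with $Q_n$ instead of $X_n$. The pathwise
bounds in Steps 1 and 2 hold with high probability.

\medskip\noindent\emph{Step 1: upper bounds.}
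We claim that, for every real $\beta$ and every $\eps>0$,
\begin{equation}\label{e:up}
\int e^{\beta Q_n}\dd\sigma\le n^{\Lambda(\beta)+\eps},\qquad
\max_\G\beta Q_n\le(\Lambda(\beta)+2+\eps)\log n .
\end{equation}
For $\beta<1$, this follows from Lemma~\ref{l:lap} with Markov's inequality, and
from Lemma~\ref{l:max} with $L=n$. For $\beta\ge1$, take $L=n^{1/2+\eta}$ and
$\gamma=1-\eta$, and write
\[
\beta Q_n=(\beta-\gamma)Q^L+H,\qquad H=\gamma Q^L+\beta(Q_n-Q^L).
\]
Lemma~\ref{l:max}, applied to $\gamma w^L$, gives
\begin{equation}\label{e:coarse}
\max_\G Q^L\le\Big(1+\frac1{4\pi}+O(\eta)\Big)\log n .
\end{equation}
By \eqref{e:small}, the weight of $H$ is at most $\gamma+o(1)$. By
\eqref{e:cov}, $\frac12\Var H=(\frac{1+\beta^2}{4\pi}+O(\eta))\log n$. The two
lemmas therefore give
\begin{equation}\label{e:H}
\int e^H\dd\sigma\le n^{\frac{1+\beta^2}{4\pi}+O(\eta)},\qquad
\max_\G H\le\Big(\frac{1+\beta^2}{4\pi}+2+O(\eta)\Big)\log n.
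\end{equation}
This proves \eqref{e:up}, because
$(\beta-1)(1+\frac1{4\pi})+\frac{1+\beta^2}{4\pi}=\Lambda(\beta)$.

Taking $\beta=\pm2\sqrt\pi$ shows that $Q_n/\log n$ takes its values in
$[x_--\eps,x_++\eps]$. Since $I$ is the Legendre transform of $\Lambda$,
\eqref{e:up} also gives the upper bounds on the measures of the level sets.

\medskip\noindent\emph{Step 2: the beam at a maximizer.}
Suppose that $Q_n(\om)\ge(x_+-\eta)\log n$. By \eqref{e:H} with
$\beta=2\sqrt\pi$, we have $Q^L(\om)\ge(1+\frac1{4\pi}-O(\eta))\log n$. Write
$Q^L=w_0(\EE_n-1)+Q'$. The weight of $Q'$ is at most $\frac12+o(1)$. For fixed
$b\in[0,2)$, Lemma~\ref{l:max} thus gives
\[
\max_\G(\gamma\EE_n+bQ')\le\Big(1+\frac{b^2}{4\pi}+O(\eta)\Big)\log n .
\]
The case $b=0$ shows that $y=\EE_n(\om)/\log n$ is bounded. Combining the two
inequalities, we get
\[
(1-b)\Big(y-1+\frac b{4\pi}\Big)\le O(\eta).
\]
Apply this with two values of $b$ close to $1$, one on each side, and let
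$\eta\to0$. This gives the claim on $\EE_n(\om^*)$, once the lower bound on the
maximum is proved.

\medskip\noindent\emph{Step 3: a second moment estimate.}
Fix $x\in[x_-,x_+]$. In the three cases of the definition of $I$, let
$(\beta_-,y,\beta_+)$ be respectively
\[
(\pi x,\,0,\,\pi x),\qquad\Big(1,\,x-\frac1\pi,\,1\Big),\qquad
\Big(1,\,1-\frac1{4\pi},\,2\pi\Big(x-1-\frac1{4\pi}\Big)\Big).
\]
In each case $y\ge0$, and
\begin{equation}\label{e:par}
x=\frac{\beta_-+\beta_+}{2\pi}+y,\quad I(x)=\frac{\beta_-^2+\beta_+^2}{4\pi}+y,\quad
\frac{\beta_-^2}{4\pi}+y\le1,\quad\frac{\beta_+^2}{4\pi}\le1 .
\end{equation}
Let $K=2i_0-1$ be a large odd integer. For $1\le i\le K$, set
\[
Y_i=Q^{n^{i/K}}-Q^{n^{(i-1)/K}}-\mathbf 1_{i=i_0}w_0(\EE_n-1),
\]
so that $Q_n=\sum_iY_i+w_0(\EE_n-1)$. The weights of the $Y_i$ vanish at $k=0$,
so the $Y_i(\om)$ are independent of $\EE_n(\om)$. For $i\ne i_0$, these weights
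tend to $0$ uniformly. Writing $\theta=n^{-s}$, we deduce from \eqref{e:cov} that
\begin{equation}\label{e:Y}
\Cov(Y_i(\om),Y_{i'}(\om'))=\mathbf 1_{i=i'}\,
\Big|\Big[\frac{i-1}K,\frac iK\Big]\cap[0,s]\Big|\,\frac{\log n}\pi+O(\sqrt{\log n}).
\end{equation}
Let $\beta_i$ equal $\beta_-$, $0$ or $\beta_+$, according as $i<i_0$, $i=i_0$ or
$i>i_0$. Let $E(\om)$ be the event
\[
0\le\EE_n(\om)-y\log n\le1,\qquad
\Big|Y_i(\om)-\frac{\beta_i}{\pi K}\log n\Big|\le(\log n)^{2/3}\quad(1\le i\le K).
\]
On this event, $|Q_n(\om)/\log n-x|\le2/K$. Give block $i$ the \emph{cost}
$\beta_i^2/(2\pi K)$ if $i\ne i_0$, and the cost $y$ if $i=i_0$. By
\eqref{e:par}, the total cost $I_K$ is at most $I(x)$, and the first $i$ blocks
cost at most $2i/K$.

Tilt $\PP$ by $\exp(\sum_i\beta_iY_i(\om))$. By Lemma~\ref{l:lap} and
\eqref{e:Y}, the variables
$(Y_i(\om)-\frac{\beta_i}{\pi K}\log n)/\sqrt{\log n}$ have bounded exponential
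moments of both signs under the tilted law. The conditions on the $Y_i$ thus hold
with tilted probability tending to $1$. Undoing the tilt gives
$\PP(E(\om))=n^{-I_K+o(1)}$.

For two points, keep all the blocks at $\om$, and keep at $\om'$ only those with
$(i-1)/K\ge s$. Let $G$ be the sum over the kept blocks of $\beta_iY_i$, where
each kept block $i_0$ contributes $(1-\frac1K)\EE_n$ instead. Lemma~\ref{l:lap}
applies to $G$, because $n\theta^2\ge n^{1/K}$ when block $i_0$ is kept at
$\om'$. By \eqref{e:Y}, the covariances between kept blocks are $o(\log n)$. The
discarded blocks cost at most $2\min(s,1)+2/K$. Markov's inequality for $e^G$
therefore gives, uniformly in the two points,
\[
\PP(E(\om)\cap E(\om'))\le n^{-2I_K+4/K+o(1)}\min(\theta^{-2},n^2).
\]
The last factor has integral $O(\log n)$. By the Paley--Zygmund inequality, the
event
\[
\mathcal A=\Big\{\sigma\big\{|Q_n/\log n-x|\le2/K\big\}\ge n^{-I(x)-1/K}\Big\}
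\]
has probability at least $n^{-5/K}$.

\medskip\noindent\emph{Step 4: concentration.}
We have $|w(J_\om)g|^2=2Q[w^2](\om)+\|w\|^2$. Apply Lemma~\ref{l:max} to the
weight $w^2/2$. For an absolute constant $C_0$, the event
\[
\mathcal B=\Big\{\max_\om|w(J_\om)g|\le C_0\sqrt{\log n}\Big\}
\]
has probability at least $1-n^{-1+o(1)}$. Hence
$\PP(\mathcal A\cap\mathcal B)\ge n^{-6/K}$.

We use Gaussian concentration in the form
$\PP(S)\,\PP(\operatorname{dist}(g,S)\ge r)\le e^{-r^2/4}$. With high
probability, $g$ belongs to $\mathcal B$ and lies within $5\sqrt{(\log n)/K}$ of
some $g'\in\mathcal A\cap\mathcal B$. At every $\om$, the two values of $Q_n$
then differ by
\[
\tfrac12\big|\langle w(J_\om)(g+g'),g-g'\rangle\big|\le5C_0K^{-1/2}\log n .
\]
Since $K$ is arbitrary, for all $x\in[x_-,x_+]$ and $\eps>0$ we have, with high
probability,
\[
\sigma\big\{|Q_n/\log n-x|\le\eps\big\}\ge n^{-I(x)-\eps}.
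\]
The choices $x=x_\pm$ give the extremes, and the continuity of $I$ gives the
lower bounds for the level sets. Finally, if $|\beta|\le2\sqrt\pi$, the supremum
$\Lambda(\beta)=\sup_x(\beta x-I(x))$ is attained in $[x_-,x_+]$. This gives the
lower bound in Corollary~\ref{cor}.
\end{proof}

\end{document}
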